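# Maximum-Likelihood Decoding of Full-Length Reed-Solomon Codes is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract**

Guruswami and Vardy showed that maximum-likelihood decoding of Reed-Solomon codes is NP-hard. Their codes, like those of the later NP-hardness proofs, evaluate on a tiny part of a field of superpolynomial size, and they asked what happens when the whole field is used. We prove that decoding full-length Reed-Solomon codes is NP-hard under randomized reductions, in every fixed characteristic. We also give deterministic reductions, over fields of polynomial size, at much smaller decoding radii than were known. At any constant rate, decoding an $(n,k)$ code is NP-hard at radius $n-k-\Omega(n/\log^4 n)$. The previous record was $n-k-n^{\alpha}$ for $\alpha<1/2$. At high rate, it is NP-hard at radius $(2/3+\varepsilon)(n-k)$.

## 1. Introduction

For a set $\mathcal D$ of $n$ elements of $\mathbb F_q$, the Reed-Solomon code $\mathbb C_q(\mathcal D,k)$ consists of the evaluations on $\mathcal D$ of all polynomials over $\mathbb F_q$ of degree less than $k$. We call the code *full-length* if $\mathcal D=\mathbb F_q$ or $\mathcal D=\mathbb F_q^*$. The search for a nearest codeword has the following decision version.

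**Problem:** MAXIMUM-LIKELIHOOD DECODING OF REED-SOLOMON CODES (MLD-RS)
**Instance:** A field $\mathbb F_q$, a set $\mathcal D\subseteq\mathbb F_q$ of size $n$, integers $k,w$, and a vector $\underline y\in\mathbb F_q^n$.
**Question:** Does $\underline y$ lie within Hamming distance $w$ of $\mathbb C_q(\mathcal D,k)$?

The problem is in NP. Since the covering radius is $n-k$, it is convenient to measure $w$ by the *gap* $d=n-k-w$.

Guruswami and Vardy [10] proved that MLD-RS is NP-complete, using $d=1$ and a field of size $2^{n^{\Omega(1)}}$. They left three questions: whether the problem is hard for full-length codes, whether it is hard at smaller radii, and whether a similar result holds for a structured family of binary codes.

On the first question, Cheng and Wan [3, 4] reduced certain discrete logarithm problems to the decoding of full-length codes, which does not give NP-hardness. On the second, Gandikota, Ghazi, and Grigorescu [7] reached $d=\Theta(\log n/\log\log n)$. Recently Wan and Zhang [19] reached $d=\lfloor n^\alpha\rfloor$ for every rational $\alpha<1/2$, at rate tending to $1/2$, over fields of size $2^{n^{\Theta(1)}}$. This is the strongest result we know of, and [19] lists both polynomial-size fields and full-length codes as open. On the algorithmic side, Brakensiek, Chen, Putterman, Zhang, and Zheng [1] (see also [12]) decode at constant rate and gap $\varepsilon n$ in time $q^{O(1)}$, provided the characteristic exceeds $k$.

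In this paper, we prove the following for every fixed characteristic $p$.

- MLD-RS is NP-hard *for full-length codes*, under randomized reductions with one-sided error (Theorem 8).
- At every constant rate, MLD-RS is NP-complete with $q=n^{O(1)}$ and $d=\Omega(n/\log^4n)$. Randomized reductions give $d=\Omega(n/\log n)$ (Theorem 11).
- MLD-RS is NP-complete with $q\le n^2$ and $w\le(2/3+\varepsilon)(n-k)$ (Theorem 13).

Several ingredients come from earlier work. The translation of decoding into products of linear factors, and the use of Weil's bound to count such products, go back to [2, 3]. As in Wan and Zhang [19], we add a pool of auxiliary points that can complete any true solution but cannot create a false one. They store the instance in a quotient vector space, which forces the field to be large. We store it in three norms, each tested against a different subfield, and an extension of degree 30 suffices. The passage to full length uses a second new idea. On all unused field elements we place a rational function that caps the agreement of every codeword, and we show that some true solution is likely to attain the cap.

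Section 2 gives the basic reduction. Section 3 extends it to full-length codes, with and without preprocessing, and Section 4 lowers the radius. Section 5 treats binary codes and lists what remains open.

## 2. MLD-RS is NP-complete over small fields

We reduce from the following NP-complete problem [15], as did [10]. Write $[t]=\{1,\dots,t\}$.

**Problem:** THREE-DIMENSIONAL MATCHING
**Instance:** A set $\mathcal T\subseteq[t]^3$.
**Question:** Does $\mathcal T$ contain a *matching*, that is, a subset in which each $b\in[t]$ occurs exactly once in each coordinate?

By adding disjoint triples, we may assume that $t$ exceeds any given constant.

Given $d$ and a finite field $K$, let $G_K$ be the group of polynomials over $K$ with constant term 1, under multiplication modulo $X^{d+1}$. Its order is $|K|^d$. For $S\subseteq K$ put
$$\Lambda_S=\prod_{a\in S}(1-aX)\in G_K .$$
For $g\in G_K$, represented with degree at most $d$, and for $h>d$, put $P_{g,h}(X)=X^hg(1/X)$.

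**Lemma 1.** *Let $\underline y$ be the evaluation of $P_{g,h}$ on $\mathcal D\subseteq K$, and let $k=h-d$. The polynomials of degree less than $k$ that agree with $\underline y$ in at least $h$ positions are in bijection with the $h$-subsets $S\subseteq\mathcal D$ such that $\Lambda_S=g$.*

*Proof.* As $f$ ranges over the polynomials of degree less than $k$, the difference $P_{g,h}-f$ ranges over the monic polynomials of degree $h$ whose reversal is $g$ modulo $X^{d+1}$. It has $h$ roots in $\mathcal D$ exactly when it equals $\prod_{a\in S}(X-a)$ for an $h$-subset $S$. ∎

Fix a prime $p$. The *basic conversion procedure* turns $\{t,\mathcal T\}$ into an instance of MLD-RS as follows.

**A. COMPUTING THE INTEGER PARAMETERS:** Let $s$ be the least power of $p^4$ with $s\ge t$. Put $(c_1,c_2,c_3)=(6,10,15)$ and $r_i=\Phi_{c_i}(s)$, where $\Phi_c$ is the $c$-th cyclotomic polynomial. Note that $r_i\ge t$. Put $r=r_1r_2r_3$ and $\ell_i=r/r_i$. Choose $d$ and $Q$ with
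$$d\ge r(t^3+t),\qquad Q=s^u\ge(600d)^7,\qquad \gcd(u,30)=1. \tag{1}$$
Unless we say otherwise, take the least such values. Put $q=Q^{30}$, $h=120d+t$, and $k=h-d$.

**B. COMPUTING THE EVALUATION SET:** Let $E=\mathbb F_q$, with subfields $F=\mathbb F_Q$ and $E_i=\mathbb F_{Q^{c_i}}$. Choose a primitive element $\gamma\in E$ and elements $\alpha_i\in E$ of order $r_i$, and put $\alpha=\alpha_1\alpha_2\alpha_3$. For $\tau=(b_1,b_2,b_3)\in[t]^3$ let $x_\tau=\gamma\,\alpha_1^{b_1}\alpha_2^{b_2}\alpha_3^{b_3}$. Define
$$\mathcal M=\{x_\tau:\tau\in\mathcal T\},\qquad \mathcal Z=\bigcup_{j=0}^{29}\alpha^jF^*,\qquad \mathcal D_0=\mathcal M\cup\mathcal Z .$$

**C. COMPUTING THE TARGET VECTOR:** Let $\mathcal I=\{x_{(b,b,b)}:b\in[t]\}$ and $g=\Lambda_{\mathcal I}$. Let $\underline y$ be the evaluation of $P_{g,h}$ on $\mathcal D_0$, and put $w=|\mathcal D_0|-h$.

Since $q$ is polynomial in $t$, the fields and the required elements can be found by exhaustive search in polynomial time. Observe that $x_\tau^{\ell_i}=\xi_{i,b_i}$, where $\xi_{i,b}=\gamma^{\ell_i}\alpha_i^{\ell_ib}$. Thus the $\ell_i$-th power of $x_\tau$ depends only on the $i$-th coordinate of $\tau$. Let $\sigma_i$ be the automorphism $x\mapsto x^{|E_i|}$ of $E$.

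**Lemma 2.**
*(a) The $r_i$ are pairwise coprime, and every $r_i$-th root of unity other than 1 generates $E_i$ over $F$.*
*(b) For each $i$, the $2t$ elements $\xi_{i,b}$ and $\sigma_i(\xi_{i,b})$, $b\in[t]$, are distinct.*
*(c) The $x_\tau$ are distinct, and $\mathcal M$ and the thirty sets $\alpha^jF^*$ are pairwise disjoint.*

*Proof.* (a) Being a fourth power, $s$ is 0 or 1 modulo each of 2, 3, and 5. Since $\Phi_{c_i}(0)=\Phi_{c_i}(1)=1$, the number $r_i$ is prime to 30. Hence $s$ has order exactly $c_i$ modulo every prime divisor of $r_i$, and so does $Q=s^u$. In particular the $r_i$ are pairwise coprime. A nontrivial $r_i$-th root of unity lies in $E_i$. One of its powers has prime order, and that power has degree $c_i$ over $F$.

(b) The $\xi_{i,b}$ are distinct because $\alpha_i^{\ell_i}$ has order $r_i\ge t$. If $\sigma_i(\xi_{i,b})=\xi_{i,b'}$, then $\gamma^{\ell_i(|E_i|-1)}$ is a power of $\alpha_i$, so $q-1$ divides $r(|E_i|-1)$. This is impossible, since $r<Q$ and $|E_i|\le Q^{15}$.

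(c) The $x_\tau$ are distinct by (b). By (a), each $\alpha_i^e$ is a power of $\alpha^e$. Therefore
$$F(\alpha^e)\text{ is the compositum of }F\text{ and the fields }E_i\text{ with }r_i\nmid e. \tag{2}$$
So $\alpha^j\notin F$ for $0<j<30$, and the cosets are disjoint. Finally, $z^r\in F$ for all $z\in\mathcal Z$, while $x_\tau^r=\gamma^r\notin F$. ∎

The next lemma says exactly what the points of $\mathcal Z$ can contribute. For $\ell$ prime to $p$, define the norm $N_\ell\rho(X)=\prod_{\zeta^\ell=1}\rho(\zeta X)$. It is multiplicative, and $N_\ell(1-aX)=1-a^\ell X^\ell$.

**Lemma 3.** *Let $L/K$ be an extension of finite fields of degree $c$, and let $\alpha\in L^*$ have order $r$. An element $\rho\in G_L$ can be written as*
$$\rho(X)=\prod_{j=0}^{c-1}\rho_j(\alpha^jX),\qquad \rho_j\in G_K, \tag{3}$$
*if and only if $N_\ell\rho$ has coefficients in $K(\alpha^\ell)$ for every divisor $\ell$ of $r$.*

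*Proof.* The norm conditions define a subgroup $W$ of $G_L$. If $\rho_j\in G_K$, then $N_\ell\rho_j$ is fixed by $\mathrm{Gal}(L/K)$ and by the substitutions $X\mapsto\zeta X$ with $\zeta^\ell=1$. It is therefore a polynomial in $X^\ell$ over $K$, and so $\rho_j(\alpha^jX)\in W$. Thus the elements (3) form a subgroup of $W$.

Conversely, let $\rho=1+\lambda X^e+\cdots$ belong to $W$, with $1\le e\le d$, and take $\ell=\gcd(e,r)$. Then $N_\ell\rho=1+\ell\lambda X^e+\cdots$, and $\ell\ne0$ in $K$. Hence $\lambda\in K(\alpha^\ell)=K(\alpha^e)$, so $\lambda=\sum_{j<c}\lambda_j\alpha^{ej}$ with $\lambda_j\in K$. Dividing $\rho$ by $\prod_j\bigl(1+\lambda_j(\alpha^jX)^e\bigr)$ leaves an element of $W$ that is 1 modulo $X^{e+1}$. After at most $d$ such steps we reach 1. ∎

We apply this with $K=F$ and $L=E$.

**Lemma 4.**
*(a) If $\Lambda_S=g$ for a subset $S\subseteq\mathcal D_0$ of any size, then $\mathcal T$ has a matching.*
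*(b) If $S_0\subseteq\mathcal M$ corresponds to a matching, then $g/\Lambda_{S_0}$ has the form (3).*

*Proof.* (a) The element $\rho=\Lambda_{S\cap\mathcal M}/g=\Lambda_{S\cap\mathcal Z}^{-1}$ has the form (3). Fix $i$. By Lemma 3 and (2), $N_{\ell_i}\rho$ has coefficients in $E_i$. Let $n_b$ be the number of $x_\tau\in S$ for which the $i$-th coordinate of $\tau$ is $b$. Then $N_{\ell_i}\rho=A(X^{\ell_i})/B(X^{\ell_i})$, where
$$A(Y)=\prod_{b=1}^t(1-\xi_{i,b}Y)^{n_b},\qquad B(Y)=\prod_{b=1}^t(1-\xi_{i,b}Y).$$
Letting $\sigma_i$ act on coefficients, we obtain
$$A\cdot\sigma_i(B)\equiv\sigma_i(A)\cdot B \pmod{Y^{\lfloor d/\ell_i\rfloor+1}} .$$
Both sides have degree at most $t^3+t\le d/\ell_i$, so they are equal. By Lemma 2(b), the factor $1-\xi_{i,b}Y$ occurs $n_b$ times on the left and once on the right. Hence $n_b=1$ for all $b$. As this holds for each $i$, the set $S\cap\mathcal M$ corresponds to a matching.

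(b) We check the conditions of Lemma 3. Let $\ell\mid r$. If $F(\alpha^\ell)=E$, there is nothing to prove. Otherwise, since any two of $E_1,E_2,E_3$ generate $E$, (2) shows that $\ell_i\mid\ell$ for some $i$. Then $x_\tau^\ell$ depends only on the $i$-th coordinate of $\tau$. This coordinate takes each value once on $S_0$ and once on $\mathcal I$. So $N_\ell(g/\Lambda_{S_0})=1$. ∎

It remains to write each $\rho_j$ as a product of distinct linear factors. We state Weil's bound in the generality that Section 3 will need. Let $e\ge0$, let $\delta\in K[X]$ be nonzero, and put $D=e+\deg\delta$. Let $H(e,\delta)$ be the direct product of the group $1+XK[X]$ modulo $X^{e+1}$ and the group $(K[X]/\delta)^*$. The *class* in $H(e,\delta)$ of a monic polynomial prime to $\delta$ consists of its reversal and its residue. For every nontrivial character $\chi$ of $H(e,\delta)$, Weil's theorem gives (see [8, 14])
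$$\Bigl|\sum_{a\in K,\ \delta(a)\ne0}\chi(X-a)\Bigr|\le D\sqrt{|K|}. \tag{4}$$
Let $K_\delta$ be the set of $a\in K$ with $\delta(a)\neq0$. By orthogonality of characters, the number $\nu_v$ of tuples in $K_\delta^v$ for which $\prod_i(X-a_i)$ lies in a given class satisfies
$$\Bigl|\nu_v-\frac{|K_\delta|^v}{|H(e,\delta)|}\Bigr|\le\bigl(D\sqrt{|K|}\bigr)^v. \tag{5}$$
In the case $H(d,1)=G_K$, we write $\nu_v(\rho)$ for the number of tuples with $\prod_i(1-a_iX)=\rho$.

**Lemma 5.** *Suppose that $|K|\ge5v^2$ and that*
$$\bigl|\nu_j(\rho)-|K|^{j-d}\bigr|\le\tfrac14|K|^{j-d}\qquad\text{for all }\rho\in G_K\text{ and }j=v-2,\,v-1,\,v. \tag{6}$$
*Then each $\rho\in G_K$ equals $\Lambda_S$ for at least $|K|^{v-d}/(2\,v!)$ subsets $S\subseteq K^*$ of size $v$. The hypotheses hold for $K=F$ and $v=4d$.*

*Proof.* At least $\frac34|K|^{v-d}$ tuples have product $\rho$. By (6), the number of these with a zero entry or a repeated entry is at most
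$$\tfrac54\Bigl(v+\tbinom v2\Bigr)|K|^{v-1-d}\le\tfrac14|K|^{v-d}.$$
This proves the first claim. For $K=F$ and $j\ge3d$, the ratio of the error in (5) to the main term $Q^{j-d}$ is at most $(d/Q^{1/6})^j$. This is less than $1/4$ by (1). ∎

**Theorem 6.** *For every prime $p$, MLD-RS is NP-complete for codes of characteristic $p$ with $q\le n^{30}$. Moreover, if $\mathcal T$ has a matching, the basic conversion procedure produces a vector with at least $(4k)!$ codewords within distance $w$.*

*Proof.* The length is at least $Q$, so $q\le n^{30}$. If $\mathcal T$ has no matching, Lemmas 1 and 4(a) show that no codeword lies within distance $w$.

Suppose that $S_0$ corresponds to a matching, and take $\rho_0,\dots,\rho_{29}$ from Lemma 4(b). By Lemma 5, $\rho_j=\Lambda_{S'_j}$ for some $4d$-subset $S'_j\subseteq F^*$. Then $S=S_0\cup\bigcup_j\alpha^jS'_j$ has $h$ elements and $\Lambda_S=g$. The number of sets $S$ obtained in this way is at least
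$$\frac{Q^{90d}}{2^{30}\,((4d)!)^{30}}\ \ge\ \frac{(600d)^{630d}}{2^{30}\,(4d)^{120d}}\ \ge\ (480d)!\ \ge\ (4k)! .$$
By Lemma 1, they give distinct codewords within distance $w$. ∎

## 3. Hardness of MLD-RS for full-length codes

To reach full length we must assign a received symbol to every element outside $\mathcal D_0$. There are so many of these that random symbols would create spurious close codewords. We use the values of a rational function of low degree instead. Let $\mathcal D$ be either $E$ or $E^*$.

**A. COMPUTING THE INTEGER PARAMETERS:** Run the basic conversion procedure, keeping $q$, $h$, and $k$. Put $\kappa=4k$, and reset $w=|\mathcal D|-h-\kappa$.

**B. CHOOSING A RATIONAL FUNCTION:** Choose $U\in E[X]$ uniformly among the monic polynomials of degree $\kappa$. Independently, choose $V\in E[X]$ uniformly among the polynomials of degree at most $3k$ that have no root in $E$.

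**C. COMPUTING THE TARGET VECTOR:** Put $y_a=P_{g,h}(a)$ for $a\in\mathcal D_0$, and $y_a=-U(a)/V(a)$ for $a\in T=\mathcal D\setminus\mathcal D_0$.

A uniform polynomial of degree at most $3k$ takes independent values at any three points. By Bonferroni's inequality, it has no root in $E$ with probability at least
$$\binom q2q^{-2}-\binom q3q^{-3}=\frac{q^2-1}{3q^2}\ge\frac14. \tag{7}$$
So $V$ can be found by rejection sampling.

A polynomial $f$ of degree less than $k$ agrees with $\underline y$ at $a\in T$ exactly when $a$ is a root of $U+fV$, which is monic of degree $\kappa$. Hence no codeword has more than $\kappa$ agreements on $T$. The next lemma shows that any large family of codewords is likely to contain one with exactly $\kappa$. Exploiting a large cluster of close codewords by a random choice is in the spirit of Dumer, Micciancio, and Sudan [5].

**Lemma 7.** *Let $\mathcal F$ be a set of at least $\kappa!$ polynomials over $E$ of degree less than $k$. With probability at least $1/98$, there is an $f\in\mathcal F$ such that $U+fV$ has $\kappa$ distinct roots in $T$.*

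*Proof.* We use the bounds $q\ge(8k)^6$ and $|T|\ge q-\sqrt q$, which follow from (1). Let $\mathcal P$ be the set of monic polynomials of degree $\kappa$ with $\kappa$ distinct roots in $T$. Then $|\mathcal P|=\binom{|T|}{\kappa}\ge q^\kappa/(2\,\kappa!)$. Let $Y$ be the number of $f\in\mathcal F$ with $U+fV\in\mathcal P$, and put $\mu=|\mathcal F|/\kappa!\ge1$. Each $U+fV$ is a uniform monic polynomial of degree $\kappa$, so $\mathbb E\,Y\ge\mu/2$.

To bound the second moment, fix distinct $f,f'\in\mathcal F$. Put $\delta=f'-f$ and $e=k-1-\deg\delta$. The pair $(U,V)$ is determined by $P=U+fV$ and $P'=U+f'V$. Since $P'-P=\delta V$, we have
$$P'\equiv P\pmod\delta,\qquad \deg(P'-P)\le\kappa-1-e. \tag{8}$$
We count the pairs in $\mathcal P^2$ that satisfy (8).

Fix $P\in\mathcal P$. Let $C=\gcd(P,\delta)$ and $j=j(P)=\deg C$. If $P'$ satisfies (8), then $C\mid P'$, and $P'/C$ has the same class as $P/C$ in $H(e,\delta/C)$. For this group $D=k-1-j$, and its order is at least $q^D(1-1/q)^D\ge q^D/2$. Apply (5) with $v=\kappa-j\ge3D$. Since $D\le q^{1/6}$, the number of tuples in the class is at most
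$$2q^{v-D}+(D\sqrt q)^v\le 2q^{v-D}+q^{2v/3}\le3q^{v-D}=3q^{3k+1}.$$
Each $P'\in\mathcal P$ accounts for $(\kappa-j)!$ tuples. So there are at most $3\kappa^{j}q^{3k+1}/\kappa!$ choices of $P'$.

Now $j(P)$ is the number of common roots of $P$ and $\delta$, and $\delta$ has fewer than $k$ roots. Hence
$$\sum_{P\in\mathcal P}\kappa^{j(P)}\le\frac{(q+k\kappa)^\kappa}{\kappa!}\le\frac{2q^\kappa}{\kappa!}.$$
Thus at most $6q^{\kappa+3k+1}/(\kappa!)^2$ pairs in $\mathcal P^2$ satisfy (8). By (7), $(U,V)$ is uniform on a set of size at least $q^{\kappa+3k+1}/4$. So $P$ and $P'$ both lie in $\mathcal P$ with probability at most $24/(\kappa!)^2$.

It follows that $\mathbb E\,Y^2\le\mathbb E\,Y+24\mu^2$. By the Cauchy-Schwarz inequality,
$$\Pr[Y>0]\ge\frac{(\mathbb E\,Y)^2}{\mathbb E\,Y+24\mu^2}\ge\frac1{2+96}.\qquad∎$$

We can now prove the main result.

**Theorem 8.** *For every prime $p$, there is a randomized polynomial-time reduction from THREE-DIMENSIONAL MATCHING to MLD-RS with $q$ a power of $p$ and $\mathcal D=\mathbb F_q$. It always maps NO instances to NO instances, and it maps YES instances to YES instances with probability at least $1/100$. The same holds for $\mathcal D=\mathbb F_q^*$. Hence these codes have no polynomial-time maximum-likelihood decoder unless $\mathrm{NP}=\mathrm{RP}$.*

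*Proof.* The length is polynomial in $t$ because $q$ is. A codeword within distance $w$ of $\underline y$ has at least $h+\kappa$ agreements, of which at most $\kappa$ lie in $T$. So it has at least $h$ agreements on $\mathcal D_0$, and $\mathcal T$ has a matching by Lemmas 1 and 4(a). This holds for every choice of $U$ and $V$.

Conversely, suppose that $\mathcal T$ has a matching. By Theorem 6, the set $\mathcal F$ of polynomials of degree less than $k$ with $h$ agreements on $\mathcal D_0$ has at least $\kappa!$ members. It does not depend on $U$ or $V$. By Lemma 7, with probability at least $1/98$ one of its members has $\kappa$ further agreements on $T$. The slack between $1/98$ and $1/100$ lets us cut off the sampling after polynomially many steps, using $U=X^\kappa$ and $V=1$ if it fails. ∎

The parameters $q$, $k$, and $w$ depend only on $t$, and they determine the code. We therefore also obtain a full-length version of the preprocessing theorem of [10].

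**Corollary 9.** *Unless $\mathrm{NP}\subseteq\mathrm P/\mathrm{poly}$, no family of polynomial-size circuits performs maximum-likelihood decoding of the explicit codes $\mathbb C_{q(t)}(\mathbb F_{q(t)},k(t))$.*

*Proof.* Given such circuits, repeat the reduction $O(t^3)$ times and accept if any run yields a YES instance. The error probability is then below $2^{-t^3}$. So one choice of the random bits works for all $\mathcal T\subseteq[t]^3$, and it can be wired into the circuit. ∎

## 4. Hardness of MLD-RS at smaller radii

### 4.1. Codes of constant rate

Lemma 4(a) remains true when points are deleted from $\mathcal Z$. To make the gap nearly proportional to the length, we replace $F^*$ by a subset only slightly larger than $d$.

A *pool* is a list of $m$ pairs $(a_i,a_i')$ made of $2m$ distinct elements of $F^*$. It is *complete* if every element of $G_F$ equals $\Lambda_S$ for a set $S$ consisting of one element from each pair. Equivalently, every element of $G_F$ is a subproduct of the quotients $\beta_i=(1-a_i'X)/(1-a_iX)$.

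Part (a) below follows Erdős and Rényi [6]. Part (b) adapts the method of [13, 16] for additive bases. Applied directly, that method loses a factor equal to the exponent of $G_F$, which exceeds $d$. We avoid the loss by using smaller generating sets for the elements of higher order.

**Lemma 10.** *Let $Q\ge(600d)^7$, with $d$ sufficiently large.*
*(a) For $m=\lceil4d\log_2Q\rceil$, a list of $m$ uniformly random pairs from $F$ is a complete pool with probability at least $1/2$.*
*(b) A complete pool with $m=O(d\log^4Q)$ can be constructed deterministically in time $Q^{O(1)}$. The implied constant in $m$ depends only on $p$.*

*Proof.* (a) The fraction of subproducts equal to $\rho$ is
$$\frac1{|G_F|}\sum_\chi\overline{\chi(\rho)}\prod_{i=1}^m\frac{1+\chi(\beta_i)}2 .$$
It is positive for every $\rho$ if the absolute values of the terms with $\chi\ne1$ sum to less than 1. For such $\chi$, (4) gives
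$$\mathbb E\,\Bigl|\frac{1+\chi(\beta_i)}2\Bigr|^2\le\frac{1+d^2/Q}2<\Bigl(\frac45\Bigr)^2.$$
So the expected sum is at most $Q^d(4/5)^m\le1/4$, and Markov's inequality applies. A zero or a repetition occurs with probability at most $(2m+1)^2/Q\le1/4$.

(b) Let $J=\lfloor\log_pd\rfloor$. For $0\le j\le J$, put $d_j=\lfloor d/p^j\rfloor$, and let $G_j$ be the truncation of $G_F$ modulo $X^{d_j+1}$. Call a set of pairs a *$j$-block* if its quotients $\beta$ generate $G_j$.

We first show that, while fewer than $Q/4$ elements have been used, we can find a $j$-block of at most $d_j\log_pQ$ pairs of unused elements. The map $\rho\mapsto X\rho'/\rho$ is a homomorphism from $G_j$ to an $\mathbb F_p$-space of dimension $d_j\log_pQ$. Its kernel is the subgroup of $p$-th powers. Keep adding unused pairs whose images lie outside the span of those already chosen, until no such pair exists.

Suppose the chosen quotients fail to generate the $p$-group $G_j$. Then they also fail to generate it modulo $p$-th powers, so some nontrivial character $\chi$ is trivial on them and on all $p$-th powers. Because the process has stopped, $\chi(1-aX)$ is constant over the unused $a\in F^*$. This makes $|\sum_a\chi(1-aX)|\ge Q/3$, contradicting (4). So the chosen pairs form a $j$-block.

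Next, take one $j$-block for each $j$, and let $\Pi_j\subseteq G_F$ be the set of subproducts of its quotients. The power $\rho^{p^j}$ depends only on the image of $\rho$ in $G_j$. So the elements $\beta^{p^j}$ from the $j$-block generate the group of $p^j$-th powers in $G_F$. Also, all $p^{J+1}$-th powers are trivial. Hence every element of $G_F$ is a product, over all $j$ and all $\beta$ in the $j$-block, of terms $\beta^{e_\beta p^j}$ with $0\le e_\beta<p$. In other words, $G_F$ is the product of the sets $\Pi_j$, with $\Pi_j$ repeated $p^{j+1}$ times.

The Plünnecke-Ruzsa inequality ([17]; see [11, Theorem 1.2]) implies that nonempty finite subsets $\mathcal A,\mathcal B_1,\dots,\mathcal B_\nu$ of an abelian group satisfy
$$|\mathcal B_1\cdots\mathcal B_\nu|\le|\mathcal A|\prod_{i=1}^\nu\frac{|\mathcal A\mathcal B_i|}{|\mathcal A|}.$$
For nonempty $\mathcal A\subseteq G_F$, put $\Delta(\mathcal A)=\log_2(|G_F|/|\mathcal A|)$. The inequality gives
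$$\Delta(\mathcal A)\le\sum_{j=0}^Jp^{j+1}\bigl(\Delta(\mathcal A)-\Delta(\mathcal A\Pi_j)\bigr).$$
So for some $j$,
$$\Delta(\mathcal A\Pi_j)\le\Bigl(1-\frac1{(J+1)p^{j+1}}\Bigr)\Delta(\mathcal A). \tag{9}$$

Let $L=\lceil\ln(2d\log_2Q)\rceil$. Construct a supply of disjoint blocks containing $(J+1)p^{j+1}L$ $j$-blocks for each $j$. For the analysis only, start from $\mathcal A=\{1\}$, so that $\Delta(\mathcal A)=d\log_2Q$. At each step consider one unspent $j$-block for each $j$, and spend one that satisfies (9), replacing $\mathcal A$ by $\mathcal A\Pi_j$. When the $j$-blocks run out for some $j$, we have $\Delta(\mathcal A)\le e^{-L}d\log_2Q\le1/2$.

Thus the subproducts from one supply cover more than half of $G_F$, and those from two disjoint supplies cover all of it. The total number of pairs is at most
$$2p(J+1)^2L\,d\log_pQ=O(d\log^4Q).$$
This is far below $Q/8$, so the construction of blocks never stalls. ∎

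**Theorem 11.** *For every prime $p$ and rational $R\in(0,1)$, there is a $c>0$ such that MLD-RS is NP-complete for codes of characteristic $p$ with*
$$q=n^{O(1)},\qquad k=\lfloor Rn\rfloor,\qquad w=n-k-\bigl\lfloor cn/(\log_2n)^4\bigr\rfloor .$$
*With $w=n-k-\lfloor cn/\log_2n\rfloor$, it is NP-hard under randomized reductions with one-sided error.*

*Proof.* Let $n$ be the least power of 2 for which the stated gap $d$ is at least $r(t^3+t)$. Take the least $Q\ge(600n)^7$ of the form required by (1). Then $Q\le s^6(600n)^7\le n^{14}$. Define $\mathcal M$ and $g$ as in Section 2, and put $h=k+d$.

Obtain a pool of $m$ pairs from Lemma 10, and let $\mathcal P$ be its set of elements. In the randomized case, output a fixed NO instance if the list contains a zero or a repetition. For small enough $c$ we have
$$30m+t^3\le\min(h,\,n-h). \tag{10}$$
Put $\mathcal D=\mathcal M\cup\mathcal Y\cup\bigcup_{j<30}\alpha^j\mathcal P$, where $\mathcal Y\subseteq F^*\setminus\mathcal P$ is chosen so that $|\mathcal D|=n$. Let $\underline y$ be the evaluation of $P_{g,h}$ on $\mathcal D$.

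Since $\mathcal D\subseteq\mathcal D_0$, Lemmas 1 and 4(a) show that NO instances go to NO instances. Suppose now that $S_0$ corresponds to a matching and the pool is complete. By (10), there is a set $\mathcal Y_1\subseteq\mathcal Y$ of size $h-t-30m$. By Lemma 4(b), $g/\Lambda_{S_0\cup\mathcal Y_1}$ has the form (3). Represent each $\rho_j$ by $m$ elements of $\mathcal P$ and multiply these by $\alpha^j$. Together with $S_0\cup\mathcal Y_1$, they form an $h$-subset $S\subseteq\mathcal D$ with $\Lambda_S=g$. Lemma 1 completes the proof. ∎

### 4.2. Two thirds of the minimum distance

We now want few errors compared with the redundancy. For this we need to represent elements of $G_K$ by barely more than $d$ linear factors, which is beyond the reach of (5).

**Lemma 12.** *Fix $0<\varepsilon<1$. If $d$ is sufficiently large and $|K|\ge d^{20/\varepsilon}$, then every element of $G_K$ equals $\Lambda_S$ for some $S\subseteq K^*$ of size $v=\lceil(1+\varepsilon)d\rceil$.*

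*Proof.* Let $\mathrm{div}_i(P)$ be the number of ordered factorizations of $P$ into $i$ monic polynomials. Let $j>d$, and let $P$ range over the monic polynomials of degree $j$ with reversal $\rho$ modulo $X^{d+1}$. Sawin [18, Theorem 1.1] proved that
$$\Bigl|\sum_P\mathrm{div}_i(P)-\tbinom{j+i-1}{j}|K|^{j-d}\Bigr|\le3\tbinom{j+i-1}{j}(i+2)^{j+d}\,|K|^{(j-d+\lfloor j/p\rfloor-\lfloor d/p\rfloor+1)/2}.$$
If the irreducible factors of $P$ have multiplicities $e_1,e_2,\dots$, then $\mathrm{div}_i(P)=\prod_\nu\binom{e_\nu+i-1}{e_\nu}$. This is a polynomial in $i$ of degree $\sum e_\nu\le j$. Its $j$-th finite difference is $j!/\prod e_\nu!$ if $P$ splits into linear factors, and 0 otherwise. Summed over $P$, this difference is $\nu_j(\rho)$. The $j$-th difference of $\binom{j+i-1}j$ is 1.

Taking differences over $i=1,\dots,j+1$ and using $p\ge2$, we obtain
$$\bigl|\nu_j(\rho)-|K|^{j-d}\bigr|\le3\cdot8^j(j+3)^{2j}\,|K|^{3(j-d)/4+1}.$$
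For $v-2\le j\le v$, the relative error is at most $3\cdot8^{2d}(2d+3)^{4d}|K|^{3/2-\varepsilon d/4}$, which is below $1/4$ for large $d$. So (6) holds, and Lemma 5 applies. ∎

**Theorem 13.** *For every prime $p$ and every $\varepsilon>0$, MLD-RS is NP-complete for codes of characteristic $p$ with $q\le n^2$ and $w\le(2/3+\varepsilon)(n-k)$.*

*Proof.* Assume that $\varepsilon<1$ is rational. Write $d_0$ and $h_0$ for the values of $d$ and $h$ in the basic conversion procedure. Let $\ell\ge(s^2+1)/2$ be the odd part of $s^2+1$, and put $d=\ell d_0$. Run the procedure with a polynomially bounded $Q$ large enough that $|E|\ge d^{20/\varepsilon}$.

Since $|E|=(s^2)^{15u}\equiv-1\pmod\ell$, the number $\ell$ divides $|E|+1$ and is prime to $|E|-1$. So the quadratic extension $E'$ of $E$ contains an element $\theta$ of order $\ell$, and no power of $\theta$ other than 1 lies in $E$. Moreover, each $a\in E$ has a unique $\ell$-th root $a^{1/\ell}$ in $E$. Let $\eta$ be a primitive element of $E'$, and put $\hat a=\eta\,a^{1/\ell}$. Our code is over $E'$, with evaluation set
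$$\mathcal D=E^*\cup\theta E^*\cup\widehat{\mathcal D_0}.$$
The union is disjoint because $\theta\notin E$ and $\hat a^\ell=\eta^\ell a\notin E$. Also $|E'|\le n^2$.

By Lemma 3, an element $\rho\in G_{E'}$ has the form $\rho_0(X)\rho_1(\theta X)$ with $\rho_0,\rho_1\in G_E$ if and only if $N_\ell\rho$ has coefficients in $E$. Put $\hat g=\Lambda_{\hat{\mathcal I}}$. For $S\subseteq\mathcal D_0$,
$$N_\ell(\Lambda_{\hat S}/\hat g)=\psi(\eta^\ell X^\ell),\qquad\text{where }\psi(Y)=\Lambda_S(Y)/g(Y)\bmod Y^{d_0+1}.$$
The coefficients of $\psi$ lie in $E$, while $\eta^{\ell e}\notin E$ for $1\le e\le d_0$. Hence $\Lambda_{\hat S}/\hat g$ has the stated form if and only if $\psi=1$.

It follows that if $\Lambda_{S'}=\hat g$ for some $S'\subseteq\mathcal D$, then $\mathcal T$ has a matching, by Lemma 4(a). Conversely, a matching gives an $h_0$-subset $S\subseteq\mathcal D_0$ with $\psi=1$. By Lemma 12, $\hat S$ extends to a set $S'\subseteq\mathcal D$ with $\Lambda_{S'}=\hat g$, of size
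$$w=h_0+2\lceil(1+\varepsilon)d\rceil\le(2+2\varepsilon+121/\ell)\,d+2\le(2+3\varepsilon)d .$$

Finally, pass to complements: $\Lambda_{S'}=\hat g$ if and only if $\Lambda_{\mathcal D\setminus S'}=\Lambda_{\mathcal D}/\hat g$. Apply Lemma 1 with this target and with $h=n-w$. The resulting instance has radius $w$ and redundancy $n-k=w+d$, and $w/(w+d)\le2/3+\varepsilon$. ∎

## 5. Discussion and open problems

Guruswami and Vardy [10] observed that concatenating their codes with a simplex code does not give a hard binary family, because the length becomes exponential. Over small fields this obstacle disappears.

**Corollary 14.** *Maximum-likelihood decoding is NP-hard for the binary concatenations of Reed-Solomon codes over $\mathbb F_{2^m}$ with the simplex code of length $2^m-1$. Under randomized reductions, this remains true when the outer code is full-length.*

*Proof.* Take $p=2$ in Theorem 6 or Theorem 8, and encode each symbol of $\underline y$ with the simplex code. Every distance is multiplied by exactly $2^{m-1}$, and the length stays polynomial. ∎

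---

The randomized half of Theorem 11 also holds in large characteristic. Its proof uses $s$ only to obtain Lemma 2(a) and the bounds $r_i\ge t$. Instead, let $r_1,r_2,r_3$ be distinct primes in $[t,2t]$ that are 1 modulo 30. Let $Q$ be the least prime that has order $c_i$ modulo $r_i$ for each $i$, and is $-1$ modulo the least power of 2 exceeding $(600n)^7$. By Linnik's theorem, $Q=n^{O(1)}$. The characteristic now exceeds $n$, so the algorithm of [1] decodes these codes in polynomial time at gap $\varepsilon n$, for every fixed $\varepsilon>0$. For such codes, the hard and easy gaps therefore differ by only a logarithmic factor.

---

Our results leave several questions open. The reduction in Theorem 8 is randomized, and its codes have rate tending to zero. We do not know how to remove either restriction. All our reductions need proper subfields, so they say nothing about prime fields, where [7] remains the best result we know. In fixed characteristic, we do not know whether decoding at constant rate is NP-hard at gap $\Omega(n)$.

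The codes of Theorem 13 have rate tending to 1, so the Guruswami-Sudan algorithm [9] corrects a fraction $1/2+o(1)$ of their minimum distance. It would be interesting to locate the threshold between $1/2$ and $2/3$. Finally, our methods do not settle the question, also raised in [10], of primitive binary BCH codes.

## References

[1] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, and K. Z. Zheng, Algorithmic list decoding of Reed-Solomon codes up to capacity, arXiv:2609.08005, 2026.

[2] Q. Cheng and E. Murray, On deciding deep holes of Reed-Solomon codes, *Proc. TAMC*, 2007.

[3] Q. Cheng and D. Wan, On the list and bounded distance decodability of Reed-Solomon codes, *SIAM J. Comput.* 37, 2007.

[4] Q. Cheng and D. Wan, Complexity of decoding positive-rate primitive Reed-Solomon codes, *IEEE Trans. Inform. Theory* 56, 2010.

[5] I. Dumer, D. Micciancio, and M. Sudan, Hardness of approximating the minimum distance of a linear code, *IEEE Trans. Inform. Theory* 49, 2003.

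[6] P. Erdős and A. Rényi, Probabilistic methods in group theory, *J. Analyse Math.* 14, 1965.

[7] V. Gandikota, B. Ghazi, and E. Grigorescu, NP-hardness of Reed-Solomon decoding, and the Prouhet-Tarry-Escott problem, *SIAM J. Comput.* 47, 2018.

[8] Z. Gao, Asymptotic distributions of the number of zeros of random polynomials in Hayes equivalence class over a finite field, arXiv:2203.06729, 2022.

[9] V. Guruswami and M. Sudan, Improved decoding of Reed-Solomon and algebraic-geometry codes, *IEEE Trans. Inform. Theory* 45, 1999.

[10] V. Guruswami and A. Vardy, Maximum-likelihood decoding of Reed-Solomon codes is NP-hard, *IEEE Trans. Inform. Theory* 51, 2005; arXiv:cs/0405005.

[11] K. Gyarmati, M. Matolcsi, and I. Z. Ruzsa, Plünnecke's inequality for different summands, arXiv:0810.1488, 2008.

[12] P. Harsha, M. Kumar, and R. Saptharishi, Reed-Solomon codes at capacity: algorithmic list-decoding and proximity gaps, arXiv:2610.08610, 2026.

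[13] H. Hatami and V. de Quehen, On the additive bases problem in finite fields, arXiv:1607.00563, 2016.

[14] D. R. Hayes, The distribution of irreducibles in GF[q, x], *Trans. Amer. Math. Soc.* 117, 1965.

[15] R. M. Karp, Reducibility among combinatorial problems, in *Complexity of Computer Computations*, Plenum, 1972.

[16] V. F. Lev, M. E. Muzychuk, and R. Pinchasi, Additive bases in abelian groups, arXiv:0812.2613, 2008.

[17] I. Z. Ruzsa, An application of graph theory to additive number theory, *Scientia Ser. A* 3, 1989.

[18] W. Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields, *Duke Math. J.* 170, 2021; arXiv:1809.05137.

[19] D. Wan and J. Zhang, NP-hardness of bounded distance decoding for Reed-Solomon codes, arXiv:2609.29120, 2026.
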